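# PCPs of Rate One from Algebraic Expander Codes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a satisfying assignment of a 3CNF with $n$ variables and $m$ clauses becomes a probabilistically checkable proof after $\varepsilon(n+m)$ bits are appended to it. The verifier reads $\mathrm{poly}(\log(n+m)/\varepsilon)$ bits. In particular, satisfiability of circuits of size $n$ has PCPs of $(1+o(1))n$ bits with polylogarithmic query complexity. Previously, even length $O(n)$ required $n^{\gamma}$ queries for a constant $\gamma>0$, or interaction. The proof rests on a new, elementary family of expander codes with low-rate Reed–Solomon constraints. Each codeword symbol can be computed locally from the message and a short advice string, so the prover never has to write the codewords down.

## 1. Introduction

How much longer than an ordinary witness must a probabilistically checkable proof (PCP) be? This question is a main motivation for seeking sparse codes that multiply like Reed–Solomon codes, the problem studied by Dinur, Liu and Zhang [DLZ] and by Kopparty and Tamo [KT]. We show that with polylogarithmically many queries the relative overhead can tend to zero.

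### 1.1 Results

For a formula $\Phi$ on $n$ variables, let $\delta_\Phi(x)$ be the relative Hamming distance from $x\in\{0,1\}^n$ to the set of satisfying assignments. Put $\delta_\Phi(x)=1$ if $\Phi$ is unsatisfiable.

**Theorem 1.** There is a uniform, nonadaptive verifier with the following properties. Its input is a 3CNF $\Phi$ with $n$ variables and $m$ clauses, and a parameter $\varepsilon\in(0,1]$. Put $M=n+m$. The verifier has oracle access to an assignment $x\in\{0,1\}^n$ and to an *advice string* $\tau$ of at most $\varepsilon M$ bits. It runs in time $\mathrm{poly}(M,1/\varepsilon)$, tosses $\log_2M+O(1)$ coins, and reads $\mathrm{poly}((\log M)/\varepsilon)$ bits.

* **Completeness.** If $x$ satisfies $\Phi$, then for some $\tau$ the verifier always accepts. This $\tau$ is computable from $\Phi$ and $x$ in time $\mathrm{poly}(M,1/\varepsilon)$.
* **Soundness.** For all $x$ and $\tau$, the verifier rejects with probability at least $\delta_\Phi(x)/2$.

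Thus $(x,\tau)$ is a binary PCP of length $n+\varepsilon M$ with soundness error $1/2$, and $\tau$ alone is a PCP of proximity.

**Corollary 2.** Fix a constant $c>0$.

**(a)** Satisfiability of Boolean circuits with $n$ nodes (inputs and fan-in-two gates) has PCPs of length $n+n/\log^c n$ with $\mathrm{polylog}\,n$ queries.

**(b)** Consider at most $n\log^c n$ constraints on $n$ bits, each given by a circuit of size at most $\log^c n$. Their solution set has a PCP of proximity of length $n/\log^c n$ with $\mathrm{polylog}\,n$ queries. This applies, for example, to every binary LDPC code.

Proposition 9 shows that $\Omega(1/\varepsilon)$ queries are necessary in Theorem 1. So for $1/M\le\varepsilon\le1/\log M$ the query complexity is optimal up to a polynomial.

The underlying codes have the following parameters.

**Theorem 3.** Fix $\rho\in(0,1)$. There are explicit Tanner codes of length $N\to\infty$ with Reed–Solomon local codes of rate $\rho+o(1)$, global rate $\rho^2\pm o(1)$, and relative distance at least $(1-\rho)^2-o(1)$. The graph degree and the alphabet size are $(\log N)^{4+o(1)}$.

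### 1.2 Previous work

The table lists the best PCPs for circuits of size $n$. Here $\gamma>0$ is an arbitrary constant.

| Source | Length in bits | Queries |
|---|---|---|
| Ben-Sasson–Sudan [BS] and Dinur [Din] | $n\,\mathrm{polylog}\,n$ | $O(1)$ |
| Gay–Jeronimo [GJ] | $O(n\log n)$ | $O(1)$ |
| Ben-Sasson–Kaplan–Kopparty–Meir–Stichtenoth [BKKMS], nonuniform | $O_\gamma(n)$ | $n^\gamma$ |
| **This paper** | $(1+o(1))n$ | $\mathrm{polylog}\,n$ |

With interaction, linear length is known [BCGRS], and so is length approaching that of the witness [RR]. To our knowledge, no PCP of length $O(n)$ with $n^{o(1)}$ queries was known. We do not obtain linear length with a *constant* number of queries, and our result is incomparable with that of [GJ].

The codes of [KT] have degree $\Theta(N^{1/(t+1)})$, proven rate $\rho^{2t+1}/(2t+1)!$ and alphabet size at least $N$, for any fixed $t\ge2$. Good multiplicative locally testable codes of constant degree, with small constant rate, were since constructed by Gay and Jeronimo [GJ], building on [LLHL], and by Li [Li]. Our codes have larger degree than these. The additional property that we need from them is Lemma 6.

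### 1.3 The idea

An algebraic PCP loses length in two places. It routes the witness through a network, which produces $\Theta(\log M)$ tables. It then encodes each table with a code of low rate, so that codewords can be multiplied.

Every routing table is a known rearrangement of bits of $x$, so the verifier can read it from $x$. We construct a code for which the encodings need not be written either. Each symbol of an encoding is a linear combination of polylogarithmically many message symbols and advice symbols, and the advice has only $O(\varepsilon M/\log M)$ bits. The prover writes $x$ and these advice strings.

Several parts of the argument adapt known ideas:

* Routing networks are standard in short PCPs [PS], and code symmetries are used to check wiring in [BKKMS, GJ].
* The Tanner codes of [DLZ, KT] also get their dimension from explicit polynomial codewords.
* The Frobenius map lowers degrees on lines in lifted codes [GKS].
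* The analysis of our local test follows [DELLM]; see also [PK].
* Our zero test is a variant of the one in [BS].
* Simulating a low-rate encoding from a high-rate one is done interactively by the code switching of [RR].

The geometry in Section 2 was suggested by the two families of rational curves in the supersingular locus of a Hilbert modular surface [BG]. None of that theory is used.

### 1.4 Tools

The proof of Theorem 1 uses four known results.

**(T1) Expander mixing.** Suppose a $Q$-regular bipartite graph has $n_0$ vertices on each side and second singular value at most $\lambda Q$. Then sets $U_1,U_2$ on opposite sides span at most $Q|U_1||U_2|/n_0+\lambda Q\sqrt{|U_1||U_2|}$ edges.

**(T2) Bivariate testing** ([PS, Theorem 9] with $\delta=1/8$). Let $\mathbb F$ be a field of size $Q$ and let $d\le Q/4$. Suppose $R:\mathbb F^2\to\mathbb F$ has degree $<d$ on every row and $C:\mathbb F^2\to\mathbb F$ has degree $<d$ on every column. If $R$ and $C$ differ at fewer than $Q^2/64$ points, then some polynomial $w$ of degree $<d$ in each variable satisfies $R=C=w$ at all but at most $Q^2/32$ points.

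**(T3) Beneš routing** [Ben]. Every permutation of $\mathbb F_2^r$ is a composition of $2r-1$ permutations of the form $w\mapsto w+\kappa(w)e$, where $e$ is a standard basis vector and $\kappa$ is $\{0,1\}$-valued. The factors can be found in time $2^{O(r)}$.

**(T4) Small-bias sets** [AGHP]. There are explicit Cayley multigraphs on $\mathbb F_2^r$ of degree $O(r^2/\mu^2)$ whose nontrivial normalized eigenvalues have absolute value at most $\mu$.

## 2. The codes

Fix integers $s,h\ge1$ and put
$$q=2^s,\qquad Q=q^2,\qquad \mathbb F=\mathbb F_Q,\qquad G=\mathbb F_2^h,\qquad D=qh^2,\qquad \lambda=\sqrt h/q .$$
For $p=(a,b)\in\mathbb F^2$ and $1\le j\le h$, define
$$\alpha_j(p)=\sum_{i=0}^{s-1}(a^jb^q)^{2^i},\qquad \beta_j(p)=\sum_{i=0}^{s-1}(a^{jq}b)^{2^i}.$$
Let $\mathrm{Tr}$ be the trace from $\mathbb F$ to $\mathbb F_2$. Since $(a^jb^q)^q=a^{jq}b$ in $\mathbb F$, we have
$$c_j(p):=\alpha_j(p)+\beta_j(p)=\mathrm{Tr}(a^jb^q)\in\mathbb F_2, \tag{1}$$
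$$\alpha_j(p)^2+\alpha_j(p)=a^jb^q+a^{jq}b. \tag{2}$$
Put $c=(c_1,\dots,c_h):\mathbb F^2\to G$. Identity (1) splits the Boolean function $c_j$ into a part of degree at most $jq/2$ in $a$ and a part of degree at most $q/2$ in $b$. These degrees will be far smaller than $Q$.

For $\ell\in\{1,2\}$ let
$$\Omega_\ell=\mathbb F^{2\ell}\times G .$$
Write a point as $(v,u)$, and group its base coordinates into pairs $p_i=(v_{2i-1},v_{2i})$. Through each point there is one *line* in each of $2\ell$ directions.

* In direction $2i-1$, the coordinate $v_{2i-1}$ varies. The other base coordinates and $u$ stay fixed.
* In direction $2i$, the coordinate $v_{2i}$ varies. The other base coordinates and $u+c(p_i)$ stay fixed.

Each line has $Q$ points and is parametrized by its varying base coordinate. Define
$$\mathcal C_\ell(d)=\{f:\Omega_\ell\to\mathbb F\ :\ f\text{ has degree}<d\text{ on every line}\}.$$
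Products of words of $\mathcal C_\ell(d)$ and $\mathcal C_\ell(d')$ lie in $\mathcal C_\ell(d+d')$. Translations of $u$ preserve these codes.

Fixing $p_1$ or $p_2$ in $\Omega_2$ gives a copy of $\Omega_1$, called a *slice*. Each line of $\Omega_2$ is a line of exactly one slice. So a word of $\mathcal C_2(d)$ restricts to a word of $\mathcal C_1(d)$ on every slice.

### 2.1 Expansion and distance

Let $\Gamma$ be the bipartite graph whose vertices are the lines of $\Omega_1$ and whose edges are its points. It is $Q$-regular, with $Q|G|$ vertices on each side. The code $\mathcal C_1(d)$ is a Tanner code on $\Gamma$.

**Lemma 4.** The second singular value of $\Gamma$ is at most $\lambda Q$. For $d<Q$, the code $\mathcal C_1(d)$ has relative distance at least $\theta(\theta-\lambda)$, where $\theta=1-d/Q$.

*Proof.* Label the lines of the two directions by their fixed data $(b,u)$ and $(a,u')$. They meet exactly when $u+u'=c(a,b)$. The Fourier transform on $G$ splits the biadjacency matrix into blocks indexed by subsets $J\subseteq[h]$:
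$$K_J(a,b)=(-1)^{\mathrm{Tr}(P_J(a)b^q)},\qquad P_J(a)=\sum_{j\in J}a^j .$$
The block $K_\emptyset$ has one nonzero singular value, equal to $Q$. Suppose $J\ne\emptyset$. Since $b\mapsto b^q$ permutes $\mathbb F$, orthogonality of characters gives
$$(K_JK_J^{\mathsf T})(a,a')=Q\cdot\mathbf 1[P_J(a)=P_J(a')].$$
Each row has at most $h$ nonzero entries. Hence $\|K_J\|\le\sqrt{hQ}=\lambda Q$.

Given a nonzero codeword, let $U_1,U_2$ be the sets of lines of each direction on which it is nonzero. Its weight is at least $\theta Q\sqrt{|U_1||U_2|}$. By (T1), $\sqrt{|U_1||U_2|}\ge(\theta-\lambda)Q|G|$. So its weight is at least $\theta(\theta-\lambda)Q^2|G|$. ∎

### 2.2 Polynomial codewords

Define functions on $\Omega_\ell$ by
$$y_j=u_j+\sum_{i\le\ell}\alpha_j(p_i),\qquad y^J=\prod_{j\in J}y_j .$$
For $\mathbf k=(k_1,\dots,k_{2\ell})$, let $\mathcal P_\ell(\mathbf k)$ be the space of functions
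$$f=\sum_{J\subseteq[h]}f_J(v)\,y^J,$$
where each $f_J$ is a polynomial of degree $<k_i$ in $v_i$ for every $i$. We write $\mathcal P_\ell(k)$ when all $k_i$ equal $k$. A *box of size* $\mathbf k$ is a set $\mathbf A=A_1\times\dots\times A_{2\ell}\subseteq\mathbb F^{2\ell}$ with $|A_i|=k_i$.

**Lemma 5.**

**(a)** Such an $f$ vanishes on $\{v\}\times G$ if and only if $f_J(v)=0$ for every $J$.

**(b)** If $\mathbf A$ is a box of size $\mathbf k$, every function $z:\mathbf A\times G\to\mathbb F$ has a unique extension $\hat z\in\mathcal P_\ell(\mathbf k)$.

**(c)** Every $f\in\mathcal P_\ell(\mathbf k)$ has degree $<k_i+D$ on each line of direction $i$.

**(d)** Products of elements of $\mathcal P_\ell(k)$ and $\mathcal P_\ell(k')$ lie in $\mathcal P_\ell(k+k'+D)$.

*Proof.* For fixed $v$, the vector $(y_1,\dots,y_h)$ ranges over a translate of $\{0,1\}^h$. Every function on such a translate is given by a unique multilinear polynomial. This proves (a). Interpolating each coefficient over $\mathbf A$ proves (b).

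On a line of direction $2i-1$, the function $y_j$ is a constant plus $\alpha_j(p_i)$. On a line of direction $2i$, it is a constant plus $\beta_j(p_i)$, by (1). In both cases its degree is at most $jq/2$. So $y^J$ has degree at most $D$ on every line, which proves (c).

By (2), $y_j^2=y_j+\varphi_j(v)$, where $\varphi_j$ has degree at most $jq$ in each variable. Therefore
$$y^Jy^{J'}=y^{J\triangle J'}\prod_{j\in J\cap J'}(y_j+\varphi_j(v)).$$
The right side is multilinear in $y$. Its coefficients have degree at most $\sum_jjq\le D$ in each variable, which proves (d). ∎

### 2.3 Local evaluation from short advice

**Lemma 6.** Let $\mathbf A\subseteq\mathbb F^4$ be a box of size $\mathbf k$, with $k_i+D\le Q$ for all $i$. There is an explicit linear map that takes a message $z:\mathbf A\times G\to\mathbb F$ and an advice string $\tau$ of at most $4DQ^3|G|$ field elements to a word $\langle z,\tau\rangle:\Omega_2\to\mathbb F$. It has these properties.

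**(a)** For every $\tau$, the word $\langle z,\tau\rangle$ equals $z$ on $\mathbf A\times G$.

**(b)** Each symbol of $\langle z,\tau\rangle$ depends on at most $Q^4$ symbols of $(z,\tau)$.

**(c)** For every $z$ there is a $\tau$ with $\langle z,\tau\rangle=\hat z$.

*Proof.* Choose sets $A_i^+\supseteq A_i$ of size $k_i+D$, and let $\mathbf A^+$ be their product. The advice is a function on $(\mathbf A^+\setminus\mathbf A)\times G$. Its length is
$$\Big(\prod_i(k_i+D)-\prod_ik_i\Big)|G|\le4DQ^3|G|.$$

Together, $z$ and $\tau$ give a function on $\mathbf A^+\times G$. Consider a line of direction 1 with $(v_2,v_3,v_4)\in A_2^+\times A_3^+\times A_4^+$. It meets $\mathbf A^+\times G$ in exactly $k_1+D$ points. Extend the function along this line by the interpolating polynomial of degree $<k_1+D$. Doing so on all these lines defines the function on $\mathbb F\times A_2^+\times A_3^+\times A_4^+\times G$. Extend in the same way in directions 2, 3 and 4, and call the result $\langle z,\tau\rangle$.

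No value is ever overwritten, which gives (a). Each of the four stages computes a new value from at most $Q$ earlier values, which gives (b). If $\tau$ is the restriction of $\hat z$, then Lemma 5(c) shows that every stage reproduces $\hat z$. This gives (c). ∎

The advice is at most a $4h^2/q$ fraction of the codeword length. Taking $q$ to be a large polynomial in $h$ makes this fraction small, while the locality stays polynomial in $h$.

**Proof of Theorem 3.** Let $h\to\infty$, let $q=\Theta(h^2\log h)$ be a power of two, and let $d=\lceil\rho Q\rceil$. Take the code $\mathcal C_1(d)$, of length $N=Q^22^h$. By Lemma 5 it contains $\mathcal P_1(d-D)$, which has dimension $(d-D)^2|G|$. Successive interpolation, as in Lemma 6, determines a codeword from its values over a $d\times d$ box. So its dimension is at most $d^2|G|$. Since $D/Q\to0$, the rate is $\rho^2\pm o(1)$. Since $\lambda\to0$, Lemma 4 gives the distance. ∎

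## 3. Local testability

Let $i\in\{1,2\}$ and $j\in\{3,4\}$. A *plane of type* $(i,j)$ in $\Omega_2$ is obtained by varying $v_i$ and $v_j$, while fixing the other two base coordinates and
$$u+\mathbf 1[i=2]\,c(p_1)+\mathbf 1[j=4]\,c(p_2).$$
It is a $Q\times Q$ grid whose rows and columns are lines of directions $i$ and $j$. There are $4Q^2|G|$ planes, and each line lies in exactly two of them.

The four planes $\Pi_{ij}$ and four lines $L_i$ through a point form a cycle, in which each line joins the two planes containing it:
$$\Pi_{13}\overset{L_1}{\longleftrightarrow}\Pi_{14}\overset{L_4}{\longleftrightarrow}\Pi_{24}\overset{L_2}{\longleftrightarrow}\Pi_{23}\overset{L_3}{\longleftrightarrow}\Pi_{13}. \tag{3}$$
We call $L_1,L_2$ *opposite* at this point, and likewise $L_3,L_4$. Opposite lines are adjacent vertices in the copy of $\Gamma$ belonging to a slice.

A function is *$d$-valid* on a plane if it has degree $<d$ on each of the $2Q$ lines of that plane.

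**Lemma 7.** Suppose $d\le Q/4$ and $\lambda\le2^{-17}$. Let $f:\Omega_2\to\mathbb F$ be $d$-valid on all but $t$ planes, where $t\le2^{-24}|G|$. Then $f$ differs from a word of $\mathcal C_2(d)$ in at most $3tQ^3$ points.

*Proof.* Give each plane $\Pi$ a valid function $w_\Pi$: take $f|_\Pi$ if this is valid, and $0$ otherwise. Call a line *bad* if the functions of its two planes disagree on it. There are at most $2Qt$ bad lines.

As long as possible, replace one $w_\Pi$ by another valid function so as to reduce the number of bad lines. This takes at most $2Qt$ steps. Let $\mathcal B$ be the final set of bad lines. We will show that $\mathcal B=\emptyset$.

This suffices. The functions $w_\Pi$ then agree at every point, so they define a word of $\mathcal C_2(d)$. This word equals $f$ on every plane that was initially valid and was never changed. It therefore differs from $f$ in at most $(t+2Qt)Q^2\le3tQ^3$ points.

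Call a plane *heavy* if it contains at least $Q/8$ lines of $\mathcal B$. The set $\mathcal H$ of heavy planes satisfies $|\mathcal H|\le16|\mathcal B|/Q$. Let $U$ consist of $\mathcal B$ and all lines of heavy planes. Then
$$|U|\le33|\mathcal B|\le66Qt\le2^{-17}Q|G|.$$
Let $X$ be the set of points at which two opposite lines both belong to $U$. Applying (T1) in each slice and summing gives
$$|X|\le2^{-17}Q|U|\le33\cdot2^{-17}Q|\mathcal B|. \tag{4}$$

*Claim: each heavy plane contains at least $Q^2/64$ points of $X$.*

Let $\Pi$ be heavy. Define $R$ on each row of $\Pi$ by the function of the other plane through that row. Define $C$ on the columns in the same way.

Suppose $R$ and $C$ differ at fewer than $Q^2/64$ points, and take $w$ from (T2). A row on which $w\ne R$ contains at least $3Q/4$ disagreements, so there are at most $Q/24$ such rows. The same holds for columns. Replacing $w_\Pi$ by $w$ would leave at most $Q/12$ bad lines in $\Pi$. This contradicts the termination of the process.

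So $R\ne C$ at $Q^2/64$ or more points. At such a point, the two neighbours of $\Pi$ in the cycle (3) disagree. Hence one of the two lines of the cycle that are not contained in $\Pi$ is bad. Its opposite line lies in $\Pi$, and therefore in $U$. The point belongs to $X$, which proves the claim.

Each point lies in four planes, so the claim gives $|\mathcal H|Q^2\le256|X|$. Let $X'$ be the union of $X$ and all heavy planes. Then $|X'|\le257|X|$.

Now count pairs $(L,\omega)$ such that $L\in\mathcal B$ and the two planes through $L$ disagree at $\omega\in L$. There are at least $\frac34Q|\mathcal B|$ such pairs. At most $4|X'|\le1028|X|$ of them have $\omega\in X'$.

Consider a pair with $\omega\notin X'$. A cycle cannot have exactly one disagreement, so another line through $\omega$ is bad. It is not opposite to $L$, because $\omega\notin X$. So it crosses $L$ inside one of the two planes through $L$, and that plane is not heavy. For each $L$ there are at most $2\cdot Q/8$ such points $\omega$.

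Using (4), we obtain
$$\tfrac34Q|\mathcal B|\le\big(1028\cdot33\cdot2^{-17}+\tfrac14\big)Q|\mathcal B|\le0.51\,Q|\mathcal B|.$$
Thus $\mathcal B=\emptyset$. ∎

## 4. Equations on the hypercube

From now on $\Phi$ is a 3CNF with $n$ variables and $m$ clauses, and $M=n+m$. By repeating literals we may assume that each clause has exactly three. Let $N=2^r$ satisfy $4M\le N<8M$. Let $W=\mathbb F_2^r$, with basis $e_1,\dots,e_r$.

**Lemma 8.** In polynomial time one can construct a system with $4r$ unknown functions $z:W\to\mathbb F$, one of which is called $z_0$, and $O(r)$ known functions $W\to\{0,1\}$. It consists of

* $O(r)$ *shift equations* $z'(w)=z(w+e)$, where $e$ is a basis vector, and
* $2r$ *pointwise equations* $E=0$, where $E$ is a polynomial of total degree at most 4 in the known functions and at most three unknowns.

Each unknown $z$ comes with a map $\mathrm{var}_z:W\to[n]$. For $x\in\{0,1\}^n$, let $x_z$ be the table $w\mapsto x_{\mathrm{var}_z(w)}$. The following hold.

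**(a)** If $x$ satisfies $\Phi$, then the tables $x_z$ solve the system.

**(b)** If the system has a solution $(z^*)$ over $\mathbb F$, then $\Phi$ is satisfiable, and every $x\in\{0,1\}^n$ satisfies
$$\delta_\Phi(x)\le8\Pr_{w\in W}\big[z_0^*(w)\ne x_{z_0}(w)\big].$$

*Proof.* Give each clause its own coset of $\mathrm{span}(e_1,e_2)$, and choose a base point $w$ in that coset. Let $\mathrm{var}(w)$, $\mathrm{var}(w+e_1)$ and $\mathrm{var}(w+e_2)$ be the three variables of the clause. At least $N/4$ positions remain. Distribute them evenly among the variables, so that each variable gets at least $\lfloor N/(4n)\rfloor\ge N/(8n)$ positions. Put $\mathrm{var}_{z_0}=\mathrm{var}$.

Let $\sigma$ be the indicator of the base points. At a base point, let $\nu_0,\nu_1,\nu_2$ be the values of the three variables that make the respective literals true. Elsewhere set them to $0$. Introduce unknowns $z^{(1)},z^{(2)}$, with shift equations $z^{(i)}(w)=z_0(w+e_i)$, and impose
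$$\sigma\cdot(z_0+\nu_0)(z^{(1)}+\nu_1)(z^{(2)}+\nu_2)=0. \tag{5}$$

Let $\pi$ be a permutation of $W$ whose cycles are the fibres of $\mathrm{var}$. By (T3), write $\pi=\pi_1\circ\dots\circ\pi_{2r-1}$ with $\pi_i(w)=w+\kappa_i(w)e_{j_i}$. Introduce unknowns $z_1,\dots,z_{2r-2}$ and $z'_0,\dots,z'_{2r-2}$, and let $z_{2r-1}$ be another name for $z_0$. For $1\le i\le2r-1$ impose
$$z'_{i-1}(w)=z_{i-1}(w+e_{j_i}),\qquad z_i=(1+\kappa_i)z_{i-1}+\kappa_iz'_{i-1}. \tag{6}$$
These equations say that $z_i=z_{i-1}\circ\pi_i$. They express every unknown as $z_0$ composed with a known permutation, and we define its variable map to be $\mathrm{var}$ composed with that permutation. The only condition that (6) places on $z_0$ is $z_0=z_0\circ\pi$. This proves (a).

In any solution, $z_0^*$ takes a constant value $\xi_i\in\mathbb F$ on $\mathrm{var}^{-1}(i)$. Put $x_i^*=\xi_i$ if $\xi_i\in\{0,1\}$, and $x_i^*=x_i$ otherwise. By (5), $x^*$ satisfies every clause. If $x_i^*\ne x_i$, then $z_0^*$ and $x_{z_0}$ differ on all of $\mathrm{var}^{-1}(i)$, which has at least $N/(8n)$ elements. This proves (b). ∎

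## 5. Proof of Theorem 1

### 5.1 Parameters

Let $s$ be the least positive integer such that $q=2^s$ satisfies
$$q/s\ge2^{29}r^3/\varepsilon. \tag{7}$$
Then $q=O\big((r^3/\varepsilon)\log(r/\varepsilon)\big)$. Put
$$k=Q/32,\qquad h=r-4\log_2k,\qquad \eta_0=\frac1{100Q^3}.$$
If $h<1$, then $n\le k^4$, and the verifier simply reads $x$ and evaluates $\Phi$. So assume $h\ge1$. Since $h\le r$, condition (7) gives $D\le k$ and $\lambda\le2^{-17}$.

Let $A\subseteq\mathbb F$ be an $\mathbb F_2$-subspace of size $k$, and let $B\subseteq\mathbb F$ be any set of size $7k$. Identify $W$ with $A^4\times G\subseteq\Omega_2$, so that each basis vector lies in one of the five factors. Note that
$$|\Omega_2|=Q^4|G|=2^{20}N .$$
Define two *slabs*
$$S_1=A^2\times\mathbb F^2\times G,\qquad S_2=\mathbb F^2\times A^2\times G.$$
The slab $S_i$ is the union of the slices obtained by fixing $p_i\in A^2$, and $S_1\cap S_2=W$.

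A basis vector has *type 2* if it lies in the third or fourth factor, and *type 1* otherwise. Translation by a basis vector of type $i$ permutes the slices of $S_i$. In the coordinates of a slice it acts only by a translation of $u$.

### 5.2 The advice and the words it defines

The advice consists of a string $\tau_z$ for each unknown $z$ of Lemma 8, and a string $\tau_E$ for each pointwise equation $E=0$. Every choice of $x$ and advice, honest or not, defines the following words on $\Omega_2$.

* For each unknown $z$, let $f_z=\langle x_z,\tau_z\rangle$, using Lemma 6 with the box $A^4$.
* For each $E$, let $f_E$ be the pointwise evaluation of $E$ in which each unknown $z$ is replaced by $f_z$, and each known function by its extension in $\mathcal P_2(k)$. The verifier computes these extensions itself.
* For each $E$, let $g_E=\langle f_E|_{A^2\times B^2\times G},\tau_E\rangle$, using Lemma 6 with the box $A^2\times B^2$.

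None of these words is stored. By Lemma 6(b), a symbol of $f_z$ or $f_E$ can be computed by reading $O(Q^4)$ symbols of $x$ and the advice. A symbol of $g_E$ requires $O(Q^8)$. The positions read do not depend on the answers.

There are $6r$ advice strings, and a field element takes $2s$ bits. By (7), the total number of advice bits is at most
$$6r\cdot4DQ^3|G|\cdot2s=\frac{48rsh^2}{q}\cdot2^{20}N\le\frac{2^{29}r^3s}{q}\,M\le\varepsilon M.$$

### 5.3 The basic test

Choose a uniform point $\omega\in\Omega_2$ and a uniform plane $\Pi$ through it. This takes $r+22$ random bits. Fix an $\mathbb F_2$-linear surjection $\mathbb F\to A$. Obtain $\omega_i$ from $\omega$ by applying this surjection to both coordinates of $p_i$. Then $\Pi$ is uniform among all planes, and $\omega_i$ is uniform in $S_i$.

The test accepts if all of the following hold.

1. On $\Pi$, every $f_z$ is $2k$-valid and every $g_E$ is $8k$-valid.
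2. For each shift equation $z'(w)=z(w+e)$ with $e$ of type $i$, we have $f_{z'}(\omega_i)=f_z(\omega_i+e)$.
3. For each $E$, we have $g_E(\omega_1)=f_E(\omega_1)$ and $g_E(\omega_2)=0$.

The test reads $O(rsQ^{10})$ bits.

### 5.4 Completeness

Suppose $x$ satisfies $\Phi$. By Lemma 6(c), choose each $\tau_z$ so that $f_z$ is the extension of $x_z$ in $\mathcal P_2(k)$. By Lemma 5(c), $f_z\in\mathcal C_2(2k)$.

Consider check 2 on one slice of $S_i$. Restricting to a slice and translating $u$ changes each $y_j$ into the corresponding function on $\Omega_1$ plus a constant. So both sides of the check, as functions on the slice, lie in $\mathcal P_1(k)$. They agree on $A^2\times G$ by Lemma 8(a). By Lemma 5(b), they agree on the whole slice.

Now fix $E$. By Lemma 5(d), $f_E\in\mathcal P_2(4k+3D)\subseteq\mathcal P_2(7k)$. Write $f_E=\sum_Jf_J(v)y^J$ accordingly. Since $f_E$ vanishes on $W$, Lemma 5(a) shows that every $f_J$ vanishes on $A^4$.

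Let $g_J$ be the remainder of $f_J$ modulo $\prod_{a\in A}(v_1-a)$ and $\prod_{a\in A}(v_2-a)$. Put
$$g=\sum_Jg_J(v)\,y^J\in\mathcal P_2(k,k,7k,7k).$$
Then $g=f_E$ on $S_1$. For fixed $(v_3,v_4)\in A^2$, the polynomial $g_J$ has degree $<k$ in each of $v_1,v_2$ and vanishes on $A^2$, so it is zero. Hence $g=0$ on $S_2$.

In particular, $g$ is the extension of $f_E|_{A^2\times B^2\times G}$ given by Lemma 5(b). By Lemma 6(c) we can choose $\tau_E$ so that $g_E=g$. By Lemma 5(c), $g\in\mathcal C_2(8k)$. All checks now pass for every choice of coins.

### 5.5 Soundness

Fix any $x$ and any advice, and let $\eta$ be the rejection probability of the basic test. We claim that
$$\eta\ge\eta_0\,\delta_\Phi(x). \tag{8}$$
We may assume that $\eta\le\eta_0$.

*Decoding the words.* Each $f_z$ and each $g_E$ fails check 1 on at most $4\eta Q^2|G|\le2^{-24}|G|$ planes. Since $8k=Q/4$, Lemma 7 gives words
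$$f_z^*\in\mathcal C_2(2k),\qquad g_E^*\in\mathcal C_2(8k)$$
that differ from $f_z$ and $g_E$, respectively, in at most
$$\Delta:=12\eta Q^5|G|$$
points. Define $f_E^*$ as $f_E$ was defined, with $f_z^*$ in place of $f_z$. The polynomial $E$ has degree at most 4, and the extensions of the known functions lie in $\mathcal C_2(2k)$. Hence $f_E^*\in\mathcal C_2(8k)$. Since $E$ involves at most three unknowns, $f_E^*$ differs from $f_E$ in at most $3\Delta$ points.

*The decoded words satisfy the identities exactly.* Each identity in checks 2 and 3 fails on at most $\eta Q^4|G|$ points of its slab. After all words are replaced by their starred versions, the number of failures is at most
$$\eta Q^4|G|+4\Delta\le49\eta Q^5|G|<\tfrac12Q^2|G|.$$
On each slice of the slab, the difference between the two starred sides is a word of $\mathcal C_1(Q/4)$. For check 2 this uses the invariance of that code under translations of $u$. By Lemma 4, a nonzero word of $\mathcal C_1(Q/4)$ has weight at least
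$$\tfrac34\big(\tfrac34-\lambda\big)Q^2|G|>\tfrac12Q^2|G|.$$
So each starred identity holds on its entire slab.

*Extracting an assignment.* Restrict to $W=S_1\cap S_2$ and put $z^*=f_z^*|_W$. The shift equations hold by check 2. By check 3, $f_E^*=g_E^*=0$ on $W$, so the pointwise equations hold too. Thus $(z^*)$ solves the system of Lemma 8.

By Lemma 6(a), $f_{z_0}$ equals $x_{z_0}$ on $W$. Lemma 8(b) now gives
$$\delta_\Phi(x)\le\frac{8\Delta}{N}=96\cdot2^{20}Q\,\eta\le\frac{\eta}{\eta_0}.$$
This proves (8).

### 5.6 Amplification

Use (T4) to put a Cayley graph with $\mu=\sqrt{\eta_0}$ on the $2^{r+22}$ seeds of the basic test. Its degree is $O(r^2Q^3)$. The final verifier chooses a uniform vertex and runs the basic test on all its neighbours. It uses $r+22=\log_2M+O(1)$ coins, and completeness is preserved.

Let $Y$ be the fraction of neighbours that reject. Then $\mathbb EY=\eta$ and $\mathbb EY^2\le\eta^2+\eta_0\eta$. By Cauchy–Schwarz and (8),
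$$\Pr[Y>0]\ge\frac{\eta}{\eta+\eta_0}\ge\frac{\delta_\Phi(x)}{1+\delta_\Phi(x)}\ge\frac{\delta_\Phi(x)}2 .$$

The number of bits read is
$$O(r^3sQ^{13})=O(q^{27})=O(\varepsilon^{-28}\log^{82}M).$$
We have not tried to optimize these exponents. The prover and the verifier perform only routing, interpolation and field arithmetic, on tables of polynomial size. This completes the proof of Theorem 1. ∎

*Remark.* The maps $\mathrm{var}_z$ and the extensions of the known functions do not depend on the proof. If they are precomputed and given as oracles, together with the list of equations, the verifier runs in time $\mathrm{poly}((\log M)/\varepsilon)$.

## 6. Consequences and a lower bound

**Proof of Corollary 2.** For (a), use one variable for each node. Each gate is described by at most four clauses, and one more clause sets the output to 1. Apply Theorem 1 with $\varepsilon=1/(6\log^cn)$.

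For (b), introduce an auxiliary variable for each gate of each constraint. This gives a 3CNF with $M=O(n\log^{2c}n)$. Apply Theorem 1 with $\varepsilon=\Theta(\log^{-3c}n)$, with two changes.

First, the auxiliary variables are not stored. The verifier computes any one of them by reading at most $\log^cn$ bits of $x$. Completeness is unaffected, and soundness holds for every assignment, including the one computed in this way.

Second, in Lemma 8 the remaining positions are distributed among the $n$ original variables only. The proof of Lemma 8(b), and hence of soundness, then bounds the relative distance measured on those variables. ∎

**Proposition 9.** There are 3CNFs with $n$ variables and $O(n)$ clauses for which any nonadaptive verifier with the completeness and soundness of Theorem 1, and with $b\ge1$ advice bits, makes $\Omega(n/b)$ queries. In particular, for $\varepsilon\ge1/M$, advice length $\varepsilon M$ requires $\Omega(1/\varepsilon)$ queries.

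*Proof.* We use the standard enumeration of proofs, as in [GR]. Ben-Sasson, Harsha and Raskhodnikova [BHR] give a constant $\delta_0>0$ and 3CNFs with $O(n)$ clauses for which distinguishing satisfying assignments from $\delta_0$-far assignments takes $\Omega(n)$ queries.

Suppose the verifier makes $T$ queries. Choose coins for $O(b/\delta_0)$ independent runs, and read all positions of $x$ that these runs query. Accept if some advice string makes every run accept.

A satisfying assignment is always accepted. A $\delta_0$-far assignment is accepted with probability at most $1/3$, by a union bound over the $2^b$ advice strings. This tester makes $O(bT)$ queries, so $bT=\Omega(n)$. ∎

Proposition 9 leaves open whether the factor $\log M$ can be removed from the query complexity in Theorem 1. For constant $\varepsilon$, removing it would give constant-query PCPs of linear length.
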